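\documentclass[12pt]{amsart}
\usepackage{geometry,hyperref,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\tK}{\widetilde K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\fe}{\mathfrak e}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medbreak{\it #1}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[De Giorgi's conjecture at fourth order]{De Giorgi's conjecture for the fourth order Allen-Cahn equation in dimensions $N\le8$}
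\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for every $\beta\ge\sqrt8$ and $N\le8$, the bounded solutions of $\Delta^2u-\beta\Delta u=u-u^3$ in $\R^N$ which are monotone in one direction are one-dimensional. This proves a conjecture of Bonheure and Hamel. We also classify the bounded stable solutions when $N\le7$. Nothing is assumed on the limits at infinity or on the growth of the energy.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper is about the bounded solutions of
\be\label{efk}
\Delta^2u-\beta\Delta u=u-u^3\ \ \text{ in }\R^N,
\ee
known as the fourth order Allen-Cahn equation or the stationary extended Fisher-Kolmogorov equation. Its solutions describe transitions between the phases $\pm1$. When $\beta\ge\sqrt8$ and $N=1$, there is an increasing solution $U$ joining $-1$ to $1$. It is unique up to shifts, and it is odd once normalized by $U(0)=0$, see~\cite{pt,vdb}. We call \emph{kinks} the functions $U(e\cdot x+c)$ with $|e|=1$. Bonheure and Hamel proposed the following counterpart of De Giorgi's conjecture.

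\begin{conj}[{\cite[Conjecture 1.2]{bh}}]\label{conj}
If $\beta\ge\sqrt8$ and $N\le8$, a bounded solution of~\eqref{efk} with $u_{x_N}>0$ has hyperplanes as level sets.
\end{conj}

They obtained the one-dimensional symmetry, in all dimensions, when $\|u\|_{L^\infty}<\sqrt5$ and $u\to\pm1$ uniformly as $x_N\to\pm\infty$.

For the second order equation $-\Delta u=u-u^3$, De Giorgi's conjecture was proved in~\cite{gg} for $N=2$, in~\cite{ac} for $N=3$, and in~\cite{sa} for $N\le8$ when the limits as $x_N\to\pm\infty$ are $\pm1$. It fails for $N\ge9$~\cite{dkw}. The remaining cases were treated in 2026 through the classification of stable solutions. This was done in~\cite{cfffs,l1} in $\R^3$, in~\cite{l2} up to $\R^7$ under an energy growth condition, and in~\cite{oa} in $\R^7$ without that condition.

Our first result is that Conjecture~\ref{conj} is true.

\begin{thm}\label{th1}
Let $\beta\ge\sqrt8$ and $N\le8$. Every bounded solution of~\eqref{efk} such that $u_{x_N}>0$ in $\R^N$ is a kink.
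\end{thm}

The second result deals with the \emph{stable} solutions, namely those for which
$$\int_{\R^N}(\Delta\xi)^2+\beta|\nabla\xi|^2+(3u^2-1)\xi^2\ge0\ \text{ for all }\xi\in C^\infty_c(\R^N).$$

\begin{thm}\label{th2}
Let $\beta\ge\sqrt8$ and $N\le7$. Every bounded stable solution of~\eqref{efk} is a kink or one of the constants $\pm1$.
\end{thm}

The proof in~\cite{oa} starts from Modica's gradient bound, of which we know no analogue for~\eqref{efk}. We follow another route, and we do not use the second order theorems. The nodal set of $u$ is regarded as a stable, almost minimal hypersurface with an unknown number of sheets. Let $E$ be the set where it is not a single flat sheet at a given large scale. We show that the capacity of $E$ is negligible, by turning any test function equal to $1$ on $E$ into a much smaller one. The main new tool is Lemma~\ref{lemlog}. It expresses that the logarithm of a suitably mollified area density is subharmonic, up to errors which stability controls independently of the number of sheets.

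Several ingredients are adapted from earlier work. The factorization of the operator is that of~\cite{bh}. Inequality~\eqref{sz} is a nonlocal form, in the spirit of~\cite{hrsv}, of the Sternberg-Zumbrun inequality~\cite{sz}. The interaction of neighbouring sheets is modelled on Wang and Wei~\cite{ww}, and it is exploited with Farina's exponential test functions~\cite{fa}. A test function depending on the distance between sheets also appears in~\cite{oa}. The passage to varifolds follows Tonegawa and Wickramasekera~\cite{tw}, and the iteration on the tilt in Lemma~\ref{lemdg} is inspired by Bellettini~\cite{be}.

\begin{rem}{\rm The proof relies on two deep results on minimal hypersurfaces, stated in Section~\ref{sec4}: Wickramasekera's regularity theory~\cite{wi}, and the stable Bernstein theorem in $\R^7$ from the preprint of Hong, Li and Wang~\cite{hlw}. We do not discuss counterexamples for $N\ge9$.}
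\end{rem}

\noindent{\bf Outline.} In Section~\ref{sec2} we write~\eqref{efk} as an integral equation and linearize it at a kink. Section~\ref{sec3} contains a priori estimates on the nodal set. In Section~\ref{sec4} we show that its large scale limits with locally finite area are flat. Theorems~\ref{th1} and~\ref{th2} are proved in Section~\ref{sec5}.

\section{The integral equation and the kink}\label{sec2}

We fix $\beta\ge\sqrt8$. Unless otherwise indicated, the constants $c,C>0$ and those implied by $\ls$ depend only on $\beta$. Bounded solutions are smooth, with bounded derivatives~\cite[Section 3]{bh}. The auxiliary function in the next proof is of the type used in~\cite{du}.

\begin{lem}
Every bounded solution of~\eqref{efk} satisfies $|u|\le1$.
\end{lem}

\begin{proof}
Let $P=\frac12(\Delta u)^2+\frac14(u^2-1)_+^2$. The last term is convex in $u$, so
$$\Delta P\ge\beta(\Delta u)^2+1_{\{|u|\le1\}}(u-u^3)\Delta u.$$
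Thus $\Delta P\ge(\Delta u)^2$ where $P\ge1/2$. If $\sup P>1/2$, this supremum is attained by a limit of translates of $u$. For that limit, $P$ is constant by the strong maximum principle. Then $\Delta u=0$, $u\in\{0,\pm1\}$ and $P=0$, which is absurd. Hence $u^2\le1+\sqrt2<5$. By \cite[Corollary 3.8]{bh}, the bound $\|u\|_{L^\infty}<\sqrt5$ implies $|u|\le1$.
\end{proof}

Adding variables, which preserves stability, we work in $\R^8$. We write $x=(x',t)\in\R^7\times\R$. The function $g(s)=3s-s^3$ increases from $-2$ to $2$ on $[-1,1]$. One has $\Delta^2-\beta\Delta+2=(a-\Delta)(b-\Delta)$ with $0<a\le b$. Therefore
\be\label{int}
u=K*g(u),
\ee
where $K$ is the convolution of two Bessel kernels. We dilate the variables by $\sqrt a$ and keep the names $u,U,K$. The kernel $K$ is positive, radial and decreasing, with $\int K=1/2$. It behaves like $|x|^{-4}$ at $0$, and $e^{\gamma|x|}\nabla^jK\in L^1$ for $\gamma<1$ and $j\le3$. With $\bar K(t)=\int K(x',t)dx'$, one has
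\be\label{kernel}
K'/K\to-1\ \text{ and }\ \bar K'/\bar K\to-1\ \text{ at }+\infty,\qquad\bar K(t)\gs e^{-|t|}.
\ee

Set $q=g'(u)\ge0$ and $p=q\nabla u$, so that $\nabla u=K*p$. We call $u:\R^8\to[-1,1]$ \emph{admissible} if it solves~\eqref{int} and
\be\label{dual}
\int q\psi\,K*(q\psi)\le\int q\psi^2\ \text{ for all }\psi\in L^2(\R^8).
\ee
Stable solutions are admissible. Indeed, if $\xi=K*(q\psi)$, stability gives $\int q\xi^2\le\int q\psi\xi$, and~\eqref{dual} follows from the Cauchy-Schwarz inequality. Solutions with $h=u_{x_N}>0$ are admissible too, because $h=K*(qh)$ and $2\psi(x)\psi(y)\le\psi(x)^2h(y)/h(x)+\psi(y)^2h(x)/h(y)$. So Theorems~\ref{th1} and~\ref{th2} both follow from the next statement.

\begin{thm}\label{th3}
An admissible solution which is nondecreasing in some direction of $\R^8$ is a kink or one of the constants $\pm1$.
\end{thm}

From now on $u$ is admissible. The admissible class is compact in $C^\infty_{loc}$ and does not contain $0$. In particular, its nonconstant monotone one-dimensional elements are kinks. Let $Z=\{u=0\}$ and $d=\dist(\cdot,Z)$.

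\begin{lem}\label{lemdecay}
If $Z=\emptyset$, then $u\equiv\pm1$. Otherwise $1-|u|+|\nabla u|\le C_\gamma e^{-\gamma d}$ for all $\gamma<1$. In particular, $|p|\ls e^{-1.9d}$.
\end{lem}

\begin{proof}
Let $u\ge0$. If $\inf u=0$, a limit of translates vanishes somewhere, hence everywhere by~\eqref{int}, which is impossible. So $\inf u\ge g(\inf u)/2>0$ and $u\equiv1$. By compactness, $1-|u|\to0$ uniformly as $d\to\infty$.

Now $1\mp u=K*(2\mp g(u))$ and $0\le2\mp g(u)\le3(1\mp u)^2$. Since $e^{\gamma|x|}K\in L^1$, the number $m_T=\sup(1-|u|)e^{\gamma\min(d,T)}$ satisfies $m_T\le m_T/2+C_\gamma$ for all $T$. The gradient is estimated by using $\nabla K$ in place of $K$.
\end{proof}

Let $q_0=g'(U(t))$ and $M=q_0U'$. Then $U'=\bar K*M$ is comparable to $\bar K$, and $|U''|\ls U'$. We set
$$\sigma=\frac1{14}\iiint K(y',t-\tau)|y'|^2M(t)M(\tau)\,dy'dt\,d\tau,\qquad c_0=\int M(t)e^tdt.$$

\begin{lem}\label{lemliou}
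If $v=K*(q_0v)$ and $|v|\le Ce^{5|t|/4}$, then $v$ is a multiple of $U'$.
\end{lem}

\begin{proof}
Inserting the bound three times in the equation gives $|v|\le CU'$. At each point, $v/U'$ is its own average for a probability measure with positive density, which gives mass at least $c$ to $\{|t|\le1\}$. So $c_1=\sup v/U'$ is approached in this slab, and some horizontal translates of $v$ converge to $c_1U'$. Apply this to $v(\cdot+y')-v$, with $y'\in\R^7$. Since $v$ is bounded, the corresponding supremum cannot be positive. Hence $v$ does not depend on $x'$, and $v=c_1U'$.
\end{proof}

\begin{lem}\label{lemlin}
For all small $\gamma>0$, the following holds with $\varpi=e^{\gamma|x'|+5|t|/4}$. Let $v$ be bounded with all its derivatives, and let $v=K*(q_0v)+G$. Write $v=h(x')U'(t)+v_1$ with $v_1(\cdot,0)=0$. Then
$$|v_1|+|\nabla v_1|+|\Delta h|+|\nabla\Delta h|\ls\varpi\,\max_{j\le3}\,\sup\,(|\nabla^jG|/\varpi).$$
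\end{lem}

\begin{proof}
We represent spherical means of $h$ by Green's formula. As $K$ is radial, this gives $K*(Mh)-hU'=\mathcal A\Delta h$, where $\mathcal A$ is a convolution in $x'$. Its kernel and the $t$-derivative of its kernel have bounded exponential moments, and $\int M\,\mathcal A1\,dt=\sigma$. With $\Delta'$ the Laplacian in $x'$, we get
\be\label{v1}
v_1=K*(q_0v_1)+\mathcal A\Delta h+G,\qquad\Delta'v=\Delta'K*(q_0v_1)+K*(M\Delta h)+\Delta'G.
\ee
These identities control $\nabla\Delta'v$, $\nabla\Delta h$ and $\nabla v_1$, so it suffices to bound $v_1$ and $\Delta h$.

If the bound fails, there is a sequence with $\gamma\to0$, $\sup(|v_1|+|\Delta h|)/\varpi=1$ and $G\to0$ in the above norm. By~\eqref{v1}, the supremum is almost attained at bounded values of $t$. After horizontal translations and normalization, $(v_1,\Delta h)$ converges to a nonzero pair $(\bar v,\vartheta)$, which is bounded in $x'$ and satisfies $\bar v(\cdot,0)=0$. Lemma~\ref{lemliou}, applied to the limit of $\Delta'v$, gives $\Delta'\bar v+\vartheta U'=c_1U'$. Taking $t=0$ shows that $\vartheta=c_1$, so $\bar v$ depends only on $t$. We multiply the first equation in~\eqref{v1} by $M$ and integrate in $t$, and we find $c_1\sigma=0$. Then $\bar v=0$ by Lemma~\ref{lemliou}, a contradiction.
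\end{proof}

\section{A priori estimates on the nodal set}\label{sec3}

Assume $Z\ne\emptyset$. Let $\nu=\nabla u/|\nabla u|$, $D=K*|p|-|\nabla u|$ and $d\pi=K(x-y)|p(x)||p(y)|dxdy$. With $\psi=f|\nabla u|$, inequality~\eqref{dual} takes the two equivalent forms
\be\label{sz}
\iint f(x)f(y)d\pi\le\int|p||\nabla u|f^2,\qquad\int|p|Df^2\le\frac12\iint(f(x)-f(y))^2d\pi.
\ee
Let $\tK(x)=K(\sqrt{1+|x|^2})$. We measure the lack of one-dimensional symmetry by
$$V(x)=\min_{|e|=1}\int\tK(x-y)\big(|p(y)|-p(y)\cdot e\big)dy.$$
The same formula with $K$ in place of $\tK$ gives $D$. Together with~\eqref{kernel}, this yields
\be\label{harnack}
V\le D,\qquad|\nabla V|\ls V,\qquad V(x)\ls e^{1.1|x-y|}V(y).
\ee

\begin{lem}\label{lemcoer}
If $u(0)=0$ and $v=u-U(t)$, then $\int\tK v^2\ls\mathcal O:=\int\tK(|p|-p_8)$.
\end{lem}

\begin{proof}
Let $\|\cdot\|$ be the norm of $L^2(\tK dx)$, a space on which convolution by $K$ is bounded. Since $|p'|^2\ls|p|-p_8$, we have $\|\nabla'v\|^2\ls\mathcal O$.

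Let $Y=(|g(u)-2\sgn t|-\kappa^2)_+$, with $\kappa$ small. If $T$ is large and $|t|\ge T$, then $Y\le C_\kappa v^2$ and $|g(u)-g(U)|\le C\kappa|v|+C_\kappa Y$. From $v=K*(g(u)-g(U))$ we deduce
$$\|v\|^2\ls\int_{|t|\ge T+1}\tK Y+\int_{|t|\le T+1}\tK v^2.$$
In $\{t\ge T\}$, the field $X=x/|x|+e_8$ satisfies $\dv(\tK X)\le-c\tK$ and $X\cdot\nabla Y\le(p\cdot X)_-\ls|p|-p_8$. We integrate by parts with a cutoff in $T\le t\le T+1$, and we argue likewise for $t\le-T$. This bounds the first integral by a multiple of $\mathcal O$ plus the second one. The same computation with $x'/|x'|$ and $v^2$ applies to the second integral. Altogether, for some $T'$,
$$\|v\|^2\ls\mathcal O+\int_{B_{T'}}v^2.$$

Suppose that $\mathcal O=o(\|v\|^2)$ along a sequence. Any limit of $u$ is a nondecreasing function of $t$ vanishing at $0$, so $u\to U$. By elliptic estimates, a subsequence of $v/\|v\|$ converges to a nonzero solution $\bar v(t)\in L^2(\tK dx)$ of $\bar v=K*(q_0\bar v)$, with $\bar v(0)=0$. The equation gives $|\bar v|\ls e^{1.1|t|}$, and Lemma~\ref{lemliou} is contradicted.
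\end{proof}

The function $v$ solves a linear elliptic equation, so $|\nabla^jv(x)|^2\le C_j\int_{B_1(x)}v^2$. Hence, for a small fixed $\delta_0$, the set
$$\Gamma=Z\cap\{V<\delta_0\}$$
is a smooth hypersurface, and $Z$ is a nearly flat graph in $B_{10}(z)$ for all $z\in\Gamma$. The optimal direction in $V(z)$ is $\nu(z)+O(\sqrt{V(z)})$. If $A$ is the second fundamental form of $\Gamma$ and $H=\dv_\Gamma\nu$, we thus have, for $z\in\Gamma$,
\be\label{near}
\int\tK(x-z)\big|u(x)-U(\nu(z)\cdot(x-z))\big|^2dx\ls V(z),\qquad|A(z)|^2\ls V(z).
\ee

Let $\lambda$ be the area measure of $\Gamma$ plus the counting measure of a maximal $1$-separated subset of $Z\setminus\Gamma$. Then $\lambda(B_2(z))$ is comparable to $1$ for all $z\in Z$. Let $\mu=\omega^2\lambda$, where $\omega\in[0,1]$ is a smooth function of $V$, equal to $1$ for $V\le\delta_0/4$ and to $0$ for $V\ge\delta_0/2$. On $\Gamma$, gradients are tangential and $d_\Gamma$ is the intrinsic distance. Fix $c_*\le10^{-4}$ such that Lemma~\ref{lemlin} holds with $\gamma=4c_*$, and set
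$$V^*(z)=\sup_{y\in\Gamma}V(y)e^{-c_*d_\Gamma(z,y)}\ \text{ on }\Gamma,\qquad V^*=V\ \text{ on }Z\setminus\Gamma.$$

Let $\hat x$ be a point of $Z$ nearest to $x$. The pairs of points attached to the same sheet form the symmetric set
$$\cN=\{(x,y):\ \hat x,\hat y\in\Gamma,\ d_\Gamma(\hat x,\hat y)\le2|\hat x-\hat y|\}.$$
We define
$$\Xi(x)=\int_{\{y:\,(x,y)\in\cN\}}K(x-y)|p(y)|dy-|\nabla u(x)|.$$
Let $Q$ be the density on $\Gamma$ of the image of $|p|\Xi\,dx$ under $x\mapsto\hat x$. Thus $Q(z)$ is the integral of $|p|\Xi$ over a normal segment $\{z+t\nu(z)\}$, with a Jacobian at most $(1+|t|)^7$.

In what follows, $o(\cdot)$ refers to arbitrary sequences of solutions and points, so the estimates are uniform.

\begin{lem}\label{lemloc}
On $\Gamma$ one has $|H|+|\nabla H|\ls V^*$. Moreover, as $\eps=V^*(z)\to0$,
$$Q(z)\ge\sigma|A(z)|^2-o(\eps)\ \ \text{ and }\ \ Q(z)\ge cV(z)-o(\eps).$$
If in addition $Z\cap B_{4|\log\eps|}(z)$ is a single graph and $|A|=o(\sqrt\eps)$ at bounded distance from $z$, then $V(z)=o(\eps)$.
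\end{lem}

\begin{proof}
Only small $\eps>0$ need be considered. Let $z=0$, $\nu(0)=e_8$, $L=|\log\eps|$ and $v=u-U$.

\step{Step 1: expansion of $u$.} Over $\{|x'|\le L/(3c_*)\}$, $\Gamma$ contains a graph $\Gamma_0$ through $0$ on which $|A|^2\ls V\ls\eps e^{2c_*|x'|}$. We apply~\eqref{near} at its points and compare their tangent kinks with $U$. This gives
\be\label{Kv}
\tK*v^2\ls\eps e^{3c_*|x'|+1.1|t|},
\ee
a bound which is trivial for larger $|x'|$. Now $v=K*(q_0v)+G$, where
$$G=K*\big(g(u)-g(U)-q_0v\big)=-K*(3Uv^2+v^3).$$
By elliptic estimates, $G$ and each of its derivatives obey the bound~\eqref{Kv}. Lemma~\ref{lemlin} yields
\be\label{exp}
u=U+hU'+v_1,\qquad|v_1|+|\nabla v_1|+|\Delta h|+|\nabla\Delta h|\ls\eps e^{4c_*|x'|+5|t|/4},
\ee
and $h^2+|\nabla h|^2\ls\eps e^{3c_*|x'|}$. Since $H=(\Delta u-\nabla^2u(\nu,\nu))/|\nabla u|$, we get $H(0)=(1+o(1))\Delta h(0)$ and $|\nabla H(0)|\ls\eps$. On bounded sets, $\nu=(\nabla h,1)+O(\eps)$, and the limits of $h/\sqrt\eps$ are harmonic.

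\step{Step 2: the other sheets.} For $|x'|\le8L$, we deduce from~\eqref{exp} that
$$|u-\sgn t|+|\nabla u|\ls e^{-0.99|t|}+\eps^{0.99}e^{5|t|/4},$$
and that the zeros with $|t|\le0.78L$ lie on $\Gamma_0$. Set
$$O=\{y:(0,y)\notin\cN\},\quad I=\{|y|\le2L,\ |y_8|\ge0.6L\},\quad Y=|g(u)-2\sgn y_8|.$$
By~\eqref{Kv}, $\int_IKY\ls\eps$. For $|y|\le2L$, one has $y\in O$ exactly when $\hat y\notin\Gamma_0$, and this requires $|y_8|\ge0.38L$.

For bounded $x$, the following three sets have mass $O(\eps^{1.05})$ for the measure $K(x-y)|p(y)|dy$: the exterior of $B_{2L}$, by~\eqref{kernel}; the set $B_{2L}\cap\{0.38L\le|y_8|\le0.6L\}$, by the above bound on $u$; and $I\setminus O$, by Lemma~\ref{lemdecay}. So $O$ can be replaced by $I$ up to $o(\eps)$. Since $|p|\ls e^{-1.9d}$, and $Y=2$ at the zeros in $I$, summing over unit balls gives
\be\label{other}
\int_OK|p|\ls\int_IKY+o(\eps)\ls\eps.
\ee
An integration by parts in $y_8$, whose boundary terms are again $O(\eps^{1.05})$, gives
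$$-\int_IK(x-y)p_8(y)dy=\int_I|\partial_8K(x-y)|Ydy+o(\eps).$$
As $|\nabla u(x)|=\nu(x)\cdot K*p(x)$, we conclude that, for bounded $x=(0,t)$,
\be\label{Xi}
\Xi(x)=\frac12\int_{\R^8\setminus O}K(x-y)|p||\nu(y)-\nu(x)|^2dy+\int_I|\partial_8K(x-y)|Ydy+o(\eps).
\ee
For any $x=(0,t)$ with $\hat x=0$, we also have $\Xi(x)\ge-\int_OK(x-y)|p|\ge-C\eps e^{1.1|t|}$. This follows from~\eqref{other}, because $B_1(x)$ meets $O$ only if $|t|\ge L/3$, and then $|p|\ls\eps e^{1.1|t|}$ in $B_1(x)$. Hence $\{|t|\ge T\}$ contributes at least $-C\eps e^{-T/2}$ to $Q(0)$.

\step{Step 3: conclusion.} A harmonic function $\phi$ in $\R^7$ has mean square at least $|\nabla\phi(0)|^2\rho^2/7$ on $\partial B_\rho$. We apply this to the limit of $\nabla h/\sqrt\eps$, which vanishes at $0$. It shows that the first term in~\eqref{Xi} contributes at least $\sigma|A(0)|^2-o(\eps)$ to $Q(0)$.

Next, $|\partial_8K|\gs K$ on $I$. So~\eqref{other} and~\eqref{Xi} imply that $V(0)\ls D(x)\ls\Xi(x)+o(\eps)$ for $|t|\le1$. This is the second bound on $Q$.

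Under the last assumptions, $|p|-p_8=o(\eps)$ on bounded sets. In $B_{2L}$, \eqref{exp} gives
$$|p|-p_8\ls e^{-1.9|t|}\min\big(1,|\nabla h|+|\nabla v_1|/U'\big)^2\ls\eps e^{4c_*|x'|+0.35|t|}.$$
Thus $V(0)=o(\eps)$ by dominated convergence.
\end{proof}

Along a sequence with $\rho\to\infty$, we say that $Z$ is \emph{layered} in $B_\rho(z)$ if it consists there of disjoint graphs over a common hyperplane, with slopes $o(1)$, on which $V=o(\rho^{-2})$. We then denote by $\ell_\pm(z)\in(0,\infty]$ the distance from $z\in Z$ to the next graph on the side of $\pm\nu(z)$, and we set $w_\pm=c_0^2\bar K(\ell_\pm)$.

\begin{lem}\label{lemtoda}
If $Z$ is layered in $B_\rho(z)$ and $\min\ell_\pm(z)\le\rho/10$, then, at $z$,
$$w_\pm\ls V,\qquad\sigma H=w_+-w_-+o(V^*),\qquad Q\ge w_++w_--o(V^*).$$
\end{lem}

\begin{proof}
We keep the previous notation. Here $\eps\to0$ and $\ell_\pm\to\infty$. Near adjacent graphs, $u$ is close to kinks of opposite orientations. This gives $w_\pm\ls V$, whence $L\le\rho/10+C$.

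Let $I_\pm=I\cap\{\pm y_8>0\}$. In $I_+$, one has $Y\ls e^{-1.9d}$ below the next graph and $Y\le4$ above it. By~\eqref{kernel}, the measure $KYdy$ on $I_+$ therefore concentrates, up to $o(\eps)$, at distance $O(1)$ from that graph and at distance $O(\sqrt{\ell_+})$ from its point nearest to $0$. In this region the graph is within $o(1)$ of a hyperplane. The same holds in $I_-$, and so
$$\int_{I_\pm}KY=\bar K(\ell_\pm)\int e^{-\tau}\big(2+g(U(\tau))\big)d\tau+o(\eps)=\frac{w_\pm}{c_0}+o(\eps).$$
In these regions, and for bounded $x$, both $K(x-y)$ and $|\partial_8K(x-y)|$ equal $(1+o(1))e^{\pm t}K(y)$. The bound on $Q$ now follows from~\eqref{Xi}.

We turn to $G$. In $B_{2L}\setminus I$, the function $3Uv^2+v^3$ may be replaced by $3Uh^2U'^2$, which is odd in $t$. In $I$, it may be replaced by $Y\sgn y_8$. By~\eqref{exp}, both changes affect $G$ by $o(\eps)$ on bounded sets. Thus the even part of $G$ in $t$ is
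$$G_e=c_0^{-1}(w_--w_+)\cosh t+o(\eps)$$
locally, with all derivatives. The weight in~\eqref{Kv} is $o(\varpi)$ at infinity. So Lemma~\ref{lemlin}, applied to the horizontal derivatives of the even part of $v$, shows that the limits of $\Delta h/\eps$ and of the even part of $v_1/\eps$ do not depend on $x'$. Multiplying~\eqref{v1} by $M$ and integrating in $t$, we obtain $\sigma\Delta h(0)=w_+-w_-+o(\eps)$.
\end{proof}

We can now transfer stability to $Z$. Consider functions $f=\varphi\eta$ of the following kind. The factor $\varphi\ge0$ is bounded on $Z$, locally Lipschitz on $\Gamma$ and constant on $Z\cap\{V\ge\delta_1\}$. The weight $\eta\in L^2(\R^8)$ is positive, and $|\nabla\eta|\le\eta/\varrho$ in $\R^8$ for some $1$-Lipschitz function $\varrho\ge r_0$.

\begin{lem}\label{lemstab}
Let $\kappa>0$. If $\delta$ is small in terms of $\kappa$, and $\delta_1,1/r_0$ are small in terms of $\delta$, then
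\begin{multline}\label{sharp}
\int_{V^*\le\delta}Qf^2d\lambda+c\int_{V^*>\delta}Vf^2d\lambda+\iint_{\cN^c\cap\{V^*(\hat x)\le\delta\}}f(\hat x)f(\hat y)d\pi\\
\le(\sigma+\kappa)\int|\nabla f|^2d\mu+C\int_{V>\delta}\big(|\nabla\varphi|^2+\varrho^{-2}\varphi^2\big)\eta^2d\lambda.
\end{multline}
Furthermore, for some fixed $\delta_1<\delta_0/4$ and $r_0$,
\be\label{stab}
\int V^*\varphi^2\eta^2d\lambda\ls\int\big(|\nabla\varphi|^2+\varrho^{-2}\varphi^2\big)\eta^2d\mu.
\ee
\end{lem}

\begin{proof}
Extend $f$ from $Z$ by $f(x)=f(\hat x)$. Then~\eqref{sz} reads
\be\label{split}
\int|p|\Xi f^2+\iint_{\cN^c}f(x)f(y)d\pi\le\frac12\iint_\cN(f(x)-f(y))^2d\pi.
\ee
Let $j=|\hat x-\hat y|+d(x)+d(y)$. By Lemma~\ref{lemdecay}, the image of $1_{\{j\ge T\}}\pi$ under $(x,y)\mapsto\hat x$ has density $O(e^{-T/2})$ on $\Gamma$, and mass $O(e^{-T/2})$ in every unit ball.

For $(x,y)\in\cN$, we join $\hat x$ to $\hat y$ by a chain of $O(1+j)$ unit discs of $Z$ centred on $\Gamma$, and we use Poincar\'e's inequality in each disc. Since $\lambda(B_\rho)\ls\rho^8$ for $\rho\ge1$, the pairs with $j\ge T$ contribute to the right-hand side of~\eqref{split} at most $Ce^{-T/4}$ times the Dirichlet integral of $f$ on the union of all such discs.

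Consider the pairs with $j\le T$ such that $V\le\delta$ somewhere on the chain. In normal coordinates, their measure tends to $K(x-y)M(x_8)M(y_8)dxdy$ in ratio as $\delta\to0$. We write $f(\hat x)-f(\hat y)$ as an integral along a geodesic and use the definition of $\sigma$. These pairs contribute at most $(\sigma+\kappa/2)\int|\nabla f|^2d\mu$. The remaining chains lie in $\{V>\delta\}$. This gives the right-hand side of~\eqref{sharp}.

On the left of~\eqref{split}, a point $x$ with $V^*(\hat x)>\delta$ contributes $|p(x)|$ times
$$D(x)f(x)^2+f(x)\int_{\{y:\,(x,y)\notin\cN\}}K(x-y)|p(y)|\big(f(y)-f(x)\big)dy.$$
Here $V(\hat x)\ge c(\delta)$ by~\eqref{harnack}. Given $T'$, we thus have $\varphi(\hat y)=\varphi(\hat x)$ for $j\le T'$ if $\delta_1$ is small. In total, the second term is then at least $-C(e^{-T'/2}+T'/r_0)\int_{V^*>\delta}f^2d\lambda$. The first term gives $c\int_{V^*>\delta}Vf^2d\lambda$, because $|p|\gs1$ near $\Gamma$ and, by compactness, $\int_{B_C(z)}|p|\gs1$ for all $z\in Z$. Choosing $T'$ and then $r_0$ large proves~\eqref{sharp}.

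The chain argument also gives $\int V^*f^2d\lambda\ls\int(Vf^2+|\nabla\varphi|^2\eta^2+\varrho^{-2}f^2)d\lambda$. We combine this with~\eqref{sharp} and $Q\ge cV-o(V^*)$, for a small fixed $\delta$. This yields~\eqref{stab} with $\lambda$ on the right. The part where $\lambda\ne\mu$ is absorbed by the left-hand side if $r_0$ is large.
\end{proof}

Let $\zeta(z)=(1+|z|^2)^{-15}$ and $\Theta_r(x)=r^{-7}\int\zeta((y-x)/r)d\mu(y)$.

\begin{cor}\label{cormono}
For $C\le r\le r'$, one has
$$r^{-5}\int V^*(y)\,\zeta((y-x)/r)\,d\lambda(y)\ls\Theta_r(x)\ls\Theta_{r'}(x),$$
and $\Theta_r(x)\gs1$ if $x\in Z$.
\end{cor}

\begin{proof}
Let $x=0$. The first inequality is~\eqref{stab} with $\varphi=1$. It implies $\Theta_C(0)\gs1$ if $0\in Z$. For $X=y\,\zeta(y/r)$, the bound $|H|+|\nabla\omega|\ls V^*$ gives
$$-r^8\partial_r\Theta_r\le\int\dv_\Gamma X\,d\mu\ls\int V^*|X|d\lambda\ls r^6\Theta_r.$$
In the last step we used~\eqref{stab} with $\eta^2=(r+|y|)\zeta(y/r)$. It remains to integrate in $r$.
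\end{proof}

\section{Large scale limits of the nodal set}\label{sec4}

From now on $u$ is nondecreasing in a direction $e_*$. A \emph{classical singularity} of a varifold is a singular point near which the support is a finite union of $C^{1,\alpha}$ hypersurfaces meeting only along their common boundary. We use the following results.

\begin{thm}[Wickramasekera~\cite{wi}]\label{thW}
Consider the stationary integral $7$-varifolds in $\R^8$ which have no classical singularity, and whose regular part satisfies $\int|A|^2\xi^2\le\int|\nabla\xi|^2$ for all $\xi$ compactly supported in it. Their singular sets are discrete. This class is compact under local mass bounds, and the convergence is smooth, with finitely many sheets, near each regular point of the limit.
\end{thm}

\begin{thm}[Hong, Li and Wang {\cite[Theorem 1.1]{hlw}}]\label{thB}
A complete, connected, two-sided stable minimal immersed hypersurface of $\R^7$ is a hyperplane.
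\end{thm}

We first quantify the fact that the sheets of $\Gamma$ do not cross. Let $r$ be large, and dilate the space by $1/r$. The measures $\lambda,\mu$ are rescaled like areas. With $W=r^2V^*$, we have
$$|A|^2+|\nabla\omega|^2\ls W,\qquad|H|+|\nabla\omega|\ls W/r.$$
Let $\psi\ge0$ be bounded and locally Lipschitz on $\Gamma$, and let $\fe=|\nabla\psi|^2+W\psi^2$ on $\Gamma$, extended by $0$ to $Z$. For a function $f(z,\nu)$, set
$$\av f(x)=\int f(x-y,\nu(y))\,\psi(y)^2d\mu(y).$$
For $x\in\Gamma$, let $P$ be the projection on $T_x\Gamma$, and let $\alpha=|P\nu(y)|$ be the sine of the angle between the tangent spaces at $x$ and $y$.

Let $Y(z,\nu)$ be orthogonal to $\nu$, and let $\dv Y$ be its divergence in $z$ along $\nu^\perp$. The divergence theorem on $\Gamma$ gives
\be\label{ibp}
|\av{\dv Y}|\ls\int(|Y|+|\nabla_\nu Y|)\,\psi\omega\sqrt\fe\,d\lambda,
\ee
where $\nabla_\nu$ is the derivative in the second argument. For a radial kernel $k$, write $k_\nu=\nu\cdot\nabla k$, $k_{\nu\nu}=\nabla^2k(\nu,\nu)$ and $X_k=\av{k_\nu\nu}$. Then $\dv_\Gamma X_k=\av{P\nu\cdot\nabla k_\nu}$. Now $P\nu=\alpha^2\nu-(\nu(x)\cdot\nu)\tau$, where $\tau$ is the projection of $\nu(x)$ on $T_y\Gamma$. This field has length $\alpha$, and its divergence in $y$ is $O(|H|)$. Integrating by parts the term containing $\tau$, we obtain
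\be\label{divX}
\dv_\Gamma X_k=\av{\alpha^2k_{\nu\nu}}+O\Big(\int|\nabla k|\big(\alpha\psi\omega\sqrt\fe+\fe/r\big)d\lambda\Big).
\ee

With $\rho=(|z|^2+r^{-2})^{1/2}$ and $k_1=\rho^{-13/2}e^{-\rho}$, we define
$$\cG_1=\av{\alpha^2(1+\rho^{-2})k_1},\qquad\theta_1=\av{\rho^{-27/4}e^{-\rho/2}},\qquad\cR_1=k_1*(\fe\lambda).$$

\begin{lem}\label{lemcross}
Let $\Omega\ge0$ be Lipschitz, with $\Omega+|\nabla\Omega|=O(|x|^{-9})$ at infinity. Then
$$\int\Omega\,\cG_1d\mu\ls\int\Big(\Omega\cR_1+\theta_1\frac{|\nabla\Omega|^2}\Omega\Big)d\mu+r^{-1/4}\int_\Gamma\Omega W\theta_1d\lambda.$$
\end{lem}

\begin{proof}
Apply~\eqref{ibp} to $\alpha^2$ times the tangential gradient of $k_1$. This allows us to replace $(k_1)_{\nu\nu}$ by $\Delta k_1$ in~\eqref{divX}. A direct computation shows that $\Delta k_1\gs(1+\rho^{-2})k_1$ for $|z|\ge C/r$. For $|z|\le C/r$, \eqref{near} gives $\alpha^2\rho^{-2}\ls W$. Since $|\nabla k_1|\ls(1+\rho^{-1})k_1$ and $\rho\ge1/r$, we get
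$$\dv_\Gamma X_{k_1}\ge c\,\cG_1-C\cR_1,\qquad|PX_{k_1}|^2\ls\theta_1\cG_1,\qquad|X_{k_1}|\ls r^{3/4}\theta_1.$$
We multiply the first inequality by $\Omega\omega^2$ and integrate by parts on $\Gamma$. The terms containing $H$ and $\nabla\omega$ produce the last integral.
\end{proof}

We return to the original variables. The next lemma is a regularity result for a single sheet.

\begin{lem}\label{lemdg}
Let $r\to\infty$ and $|e|=1$. Assume that $\lambda(B_{4r})=O(r^7)$ and that $\mu(B_{4r}\cap\{1-\nu\cdot e>a\})=o(r^7)$ for all $a>0$. Then $Z\cap B_{r/2}$ lies in one graph over $e^\perp$ with slope $o(1)$, and $V=o(r^{-2})$ on it.
\end{lem}

\begin{proof}
Let $\vartheta=1-\nu\cdot e$ and $\vartheta_a=(\vartheta-a)_+$, with $a<1/2$. We have
$$K*(|p|\vartheta_a)\ge K*\big((1-a)|p|-p\cdot e\big)=(1-a)D+|\nabla u|(\vartheta-a).$$
So~\eqref{sz}, with $f=\vartheta_a\xi$, gives
\be\label{cacc}
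\int|p|D\vartheta_a\xi^2\le\iint\vartheta_a(x)\vartheta_a(y)(\xi(x)-\xi(y))^2d\pi.
\ee
For $\rho\le2r$, let $I_1,I_2,I_3$ be the masses of $B_\rho\cap\{\vartheta>a\}$ for the measures $\mu$, $|p|Ddx$ and $|p|\,((|\cdot|^2K)*|p|)dx$. A prime means that $(a,\rho)$ is replaced by $(a+\gamma,\rho-\gamma r)$, where $\gamma\ge r^{-1/2}$ is small. We claim that
$$I_2'\ls\gamma^{-3}r^{-2}I_3,\qquad(I_1')^{5/7}\ls\gamma^{-4}(r^{-2}I_1+I_2),\qquad I_3'\ls I_1+\gamma^{-2}rI_2+1.$$

The first inequality is~\eqref{cacc}. The second is the Sobolev inequality of Michael and Simon~\cite{ms} for $\vartheta_{a+\gamma/2}\,\omega\xi$. Indeed, $|A|^2+|\nabla\omega|^2\ls V$, and on normal segments of length $c\gamma$ issued from the support of this function one has $\vartheta>a$ and $|p|D\gs V$.

For the third one, let $\vartheta(x)>a+\gamma$. The points with $d(x)\ge4\log r$ contribute $O(1)$. Those with $V(\hat x)\le c\gamma^2$ and $\vartheta(\hat x)>a+\gamma/2$ contribute $O(I_1)$, because $\vartheta>a$ in $B_1(\hat x)$. For the others, either $V(\hat x)\ge c\gamma^2$, or $|\nu-\nu(x)|\ge\gamma/4$ in $B_1(\hat x)$. In both cases $D(x)\gs\gamma^2e^{-1.1d(x)}$, whereas $(|\cdot|^2K)*|p|\ls e^{-0.9d}$. The claim follows.

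Let $y=r^{-7}(I_1+rI_2)$. Fix a small $a$ and start from $\rho=2r$. Then $y=o(1)$, since $I_2=O(r^5)$ by~\eqref{sz}. Using the three inequalities with $\gamma=2^{-j}a/6$ at stage $j$, we get
$$y_{j+1}\le C_a^{j+1}\big((y_j+r^{-7})^{7/5}+(y_j+r^{-7})/r\big).$$
After $O(\log\log r)$ stages, $y_j=o(r^{-7})$. So $I_1,I_2\to0$ at the level $2a$ in $B_{3r/2}$.

Let $z\in Z\cap B_r$ and consider a limit of $u(z+\cdot)$. If it is not a kink, then its function $D$ is positive, so that $\vartheta\le2a$ wherever $p\ne0$. In all cases $V(z)\le Ca$ eventually, and then $I_1\to0$ gives $\vartheta(z)\le3a$. Thus $V\to0$ and $\nu\to e$ on $Z\cap B_r$. Two consecutive zeros on a line parallel to $e$ cannot both satisfy $\nu\cdot e>0$, so there is only one graph.

Finally, suppose that the maximum of $V\dist(\cdot,\partial B_r)^2$ on $Z\cap B_r$ does not tend to $0$. Let $z$ be a maximum point and $\eps=V(z)$. Then $V^*\ls\eps$ in a ball about $z$ of radius comparable to $\eps^{-1/2}$. After dilation by $\sqrt\eps$, the slope tends to $0$, and $H\to0$ in $C^{0,1/2}$ by Lemma~\ref{lemloc}. Schauder estimates give $|A|=o(\sqrt\eps)$ near $z$. This contradicts the last assertion of Lemma~\ref{lemloc}.
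\end{proof}

\begin{prop}\label{propflat}
Let $r\to\infty$ with $\Theta_r(0)$ bounded. Along a subsequence, the rescaled measures $\mu$ converge to a locally finite sum of parallel hyperplanes with integer multiplicities, and $Z/r$ converges locally to their union. Locally near a hyperplane of multiplicity one, $Z$ is a single graph with slope $o(1)$ on which $V=o(r^{-2})$.
\end{prop}

\begin{proof}
{\it Step 1: the limit varifold.} By Corollary~\ref{cormono}, $\int V^*d\lambda=O(r^5)$ in balls of radius $O(r)$. By the coarea formula, for a suitable $\delta\in(\delta_0/4,\delta_0/2)$, the first variation of $Z\cap\{V<\delta\}$ is $O(r^5)$ in such balls. Allard's compactness theorem~\cite{al} provides a stationary integral limit, whose weight is the limit of $\mu$. Let $\Sigma$ be its support. The bound $\Theta_{\kappa r}\gs1$ on $Z$, for every small $\kappa$, shows that $Z/r\to\Sigma$.

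We use~\eqref{sharp} with $\varphi=1$ and $\eta^2=(\xi^2+\kappa\zeta)(\cdot/r)$, together with $Q\ge\sigma|A|^2-o(V^*)$. The $L^2$ norm of the second fundamental form is lower semicontinuous~\cite{hu}, and the sets $\{V^*>\delta\}$, whose rescaled measure tends to $0$, do not affect its weak limit. Letting $r\to\infty$ and then $\delta,\kappa\to0$, we find that the regular part of $\Sigma$ is stable.

Next we use Lemma~\ref{lemcross} with $\psi=1$ and $\Omega=\xi^2$. Its right-hand side is bounded by Corollary~\ref{cormono}. So $\alpha^2|x-y|^{-17/2}$ is locally integrable on $\Sigma\times\Sigma$. At a classical singularity, two sheets would meet at a nonzero angle by Hopf's lemma, and this integral would diverge. Hence Theorem~\ref{thW} applies.

\step{Step 2: flatness.} Call $e_*$ the vertical direction. Outside $\Sigma$, the sign of $u$ converges to a locally constant function which is nondecreasing along $e_*$. This function jumps across $\Sigma$ at each regular point with nonvertical tangent space, hence across the whole component of the regular part containing that point. Such a component has a normal with $\nu\cdot e_*\ge0$, and $\nu\cdot e_*>0$ by the maximum principle for the Jacobi equation. So each component is either vertical or a graph.

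Consider a cone which is a limit, in the class of Theorem~\ref{thW}, of hypersurfaces with this property. Its link is smooth, hence connected, and $\nu\cdot e_*$ has one sign on it. Integrating the Jacobi equation on the link gives $|A|^2\nu\cdot e_*=0$. So the cone is flat or vertical, and a vertical cone with smooth link is also flat. By Theorem~\ref{thW}, the convergence is then smooth at the vertex. Applied to tangent cones, this shows that $\Sigma$ is smooth. Its vertical components are flat by Theorem~\ref{thB}.

Suppose that a graph component is not flat. We may assume that its curvature is bounded. Indeed, otherwise a blow-up at suitable points yields a complete nonflat stable limit with bounded curvature, which is again vertical or a graph, hence a graph by Theorem~\ref{thB}. Let $\mathcal D\subset\R^7$ be the domain of the graph. Above a sequence tending to $x_0\in\partial\mathcal D$, one has $\nu\cdot e_*\to0$. The corresponding translates converge to a vertical hyperplane $\Pi\times\R$, by Theorem~\ref{thB}. The hyperplane $\Pi$ contains $x_0$ and misses $\mathcal D$, where the slope is locally bounded. Thus $\mathcal D$ is convex. The calibration by $\nu$ in $\mathcal D\times\R$ then bounds the area of the graph in each ball by the area of the sphere. The previous paragraph now applies to a tangent cone at infinity, and shows that the graph is flat. This is a contradiction. The components of $\Sigma$ are therefore disjoint hyperplanes.

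\step{Step 3: multiplicity one.} Consider a small cylinder about a piece of a hyperplane of multiplicity one, with normal $e$. Let $\chi$ be smooth, equal to $0$ below $1/4$ and to $1$ above $1/2$. Let $n_\pm(x')$ be the sum of $\omega^2\chi(\pm\nu\cdot e)$ over the points of $\Gamma$ in the cylinder which project on $x'$. By varifold convergence, $\mu\{|\nu\cdot e|<1-a\}=o(r^7)$ in the cylinder for all $a>0$. Since $\int Vd\lambda=O(r^5)$, the total variation of $n_\pm$ is $o(r^6)$. Moreover, $n_\pm$ is an integer outside a set of measure $o(r^7)$, and the mean of $n_++n_-$ tends to $1$. By Poincar\'e's inequality, the mean of one of $n_\pm$ tends to $0$. So Lemma~\ref{lemdg} applies with $e$ or $-e$.
\end{proof}

\section{Proof of the one-dimensional symmetry}\label{sec5}

Let $s$ be large. We call $z\in Z$ \emph{isolated} if $V^*(z)\le s^{-2}$ and $Z\cap B_s(z)$ lies in the graph of a $\frac14$-Lipschitz function. Let $E$ be the set of the other points of $Z$. By Lemma~\ref{lemcoer} and~\eqref{harnack}, $V\ge e^{-2s}$ on $E$. We set
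$$R=e^{12s},\qquad\eta^2=(1+|x|/R)^{-9},\qquad\|\varphi\|^2=\int\big(|\nabla\varphi|^2+R^{-2}\varphi^2\big)\eta^2d\mu.$$
A \emph{competitor} is a function $\varphi:Z\to[0,1]$ which is locally Lipschitz on $\Gamma$, equal to $1$ on $E$, and such that $\|\varphi\|<\infty$. The constant $1$ is a competitor, since $\int\eta^2d\lambda\ls R^8$. By~\eqref{stab}, every competitor satisfies
\be\label{massE}
e^{-2s}\int_E\eta^2d\lambda\le\int_EV^*\eta^2d\lambda\ls\|\varphi\|^2.
\ee

We now choose the kernel used to mollify the density. Let $G_0$ be the fundamental solution of $1-\Delta$ in $\R^8$. The function $\frac2{22!}\int_0^\infty G_0(az)a^{29}e^{-a}da$ has integral $(1+|\ell|)^{-23}$ over each hyperplane $\{z\cdot e=\ell\}$. Let $k$ be its convolution with a radially decreasing mollifier supported in $B_\kappa$, and let $\bar k(\ell)$ be the hyperplane integral of $k$. Then $k\ge c\zeta$, $|\nabla^jk|\le C_{j,\kappa}\zeta$, and $0.99\le\bar k(0)\le1$ for small $\kappa$. Define
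$$\theta_r[\psi](x)=r^{-7}\int k((x-y)/r)\,\psi(y)^2d\mu(y).$$
Isolated points have mass $O(r^7)$ in balls of radius $r\le s$. Hence
\be\label{Theta}
\Theta_r\ls1+\theta_r[\psi]\ \ \text{ if }r\le s\text{ and }\psi\ge1\text{ on }E.
\ee

\begin{lem}\label{lemlog}
One can fix $\kappa$ so that the following holds. Let $\psi\ge0$ be bounded, locally Lipschitz on $\Gamma$, constant on $\{V\ge\delta_1\}$ and at least $1$ on $E$. If $r\le s$ is large in terms of $\sup\psi$, then $\theta=\theta_r[\psi]$ satisfies
$$\int\frac{|\nabla\theta|^2}{\theta(1+\theta)}\,\eta^2d\mu\ls\|\psi\|^2.$$
\end{lem}

\begin{proof}
We dilate by $1/r$ and use the notation of Section~\ref{sec4}, so that $\theta=\av k$. We still write $R$ for the rescaled radius. Constants $C$ do not depend on $\kappa$. Set
$$\Omega=\frac{\eta^2}{1+\theta},\qquad k_2=k_1+(1+|z|)^{-24},\qquad\cR=k_2*(\fe\lambda).$$
By~\eqref{Theta} and Corollary~\ref{cormono}, $\int k_2(x-y)\Omega(x)d\mu(x)\le C_\kappa\eta(y)^2$. With~\eqref{stab}, this gives
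\be\label{fubini}
\int\Omega\,(\cR+R^{-2}\theta)\,d\mu\le C_\kappa\|\psi\|^2.
\ee

\step{Step 1: pointwise inequalities.} The field $z\rho^{-27/4}$ has tangential divergence at least $\rho^{-27/4}/4$. Cutting it off for $|z|\ge1$ and integrating by parts in $y$, we obtain the Hardy type inequality
\be\label{hardy}
\theta_1\le C(\theta+\cR).
\ee

The inequality $\bar k\bar k''\ge\frac{24}{23}\bar k'^2$ holds for $|\ell|\ge\kappa$, because it is preserved by positive superpositions. For $|\ell|\le\kappa$, we have $|\bar k'|\le C$ and $\bar k''\ge-C/\kappa$. So there is a radial $0\le\phi\in C_c^\infty(\R^8)$, independent of $\kappa$ and with hyperplane integrals $\bar\phi$, such that
$$b_1=\frac{\bar k'}{\bar k},\quad b_2=\frac{\bar k''+\kappa^{-1}\bar\phi(\cdot/\kappa)}{\bar k}\quad\text{satisfy}\quad b_2\ge\frac{24}{23}b_1^2,\quad b_2\ge c(1+|\ell|)^{-2}.$$
We evaluate $b_1,b_2$ at $\ell=z\cdot\nu$, and we set $\cG=\av{\alpha^2b_2k}$. The functions
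$$k_\nu-b_1k\qquad\text{and}\qquad k_{\nu\nu}+\kappa^{-8}\phi(z/\kappa)-b_2k$$
are radial and have zero integral in each hyperplane $\{z\cdot\nu=\ell\}$. By radial integration, each of them is $\dv Y$ for a tangential field with $|Y|+|\nabla_\nu Y|\le C_\kappa(1+|z|)^{-28}$.

We apply~\eqref{ibp} to the first field multiplied by the components of $P\nu$. This gives $PX_k=\av{b_1kP\nu}+O_\kappa(\sqrt{\theta\cR})$. Likewise $\av{\nabla k}-X_k=O_\kappa(\sqrt{\theta\cR})$, since $\nabla k-k_\nu\nu$ is a tangential gradient. By the Cauchy-Schwarz inequality,
\be\label{grad}
\max(|\nabla\theta|,|PX_k|)\le\Big(\frac{23}{24}\theta\cG\Big)^{1/2}+C_\kappa(\theta\cR)^{1/2}\ \text{ on }\Gamma.
\ee
We then apply~\eqref{ibp} to the second field multiplied by $\alpha^2$. We use~\eqref{divX}, the lower bound on $b_2$, and $\av{\alpha^2\kappa^{-8}\phi(z/\kappa)}\le C\sqrt\kappa\,\cG_1$. The result is
\be\label{subh}
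\dv_\Gamma X_k\ge0.99\,\cG-C\sqrt\kappa\,\cG_1-C_\kappa\cR.
\ee

\step{Step 2: integration.} Let $\mathcal T=\int\Omega\cG\,d\mu$, which is finite, and $\mathcal B=r^{-1/4}\int_\Gamma\Omega W(\theta+\theta_1)d\lambda$. By~\eqref{grad} and~\eqref{fubini},
\be\label{goal}
\int\Omega\frac{|\nabla\theta|^2}\theta d\mu\le2\mathcal T+C_\kappa\|\psi\|^2.
\ee
We multiply~\eqref{subh} by $\Omega\omega^2$ and integrate by parts. Since $|\nabla\Omega|\le\Omega(|\nabla\theta|/\theta+C/R)$, \eqref{grad} yields
$$0.99\,\mathcal T\le0.97\,\mathcal T+C\sqrt\kappa\int\Omega\cG_1d\mu+C_\kappa(\|\psi\|^2+\mathcal B).$$
Lemma~\ref{lemcross}, \eqref{hardy}, \eqref{goal} and $|\nabla\theta|\le C_\kappa\theta$ give $\int\Omega\cG_1d\mu\le C\mathcal T+C_\kappa(\|\psi\|^2+\mathcal B)$. We fix $\kappa$ small and get $\mathcal T\ls\|\psi\|^2+\mathcal B$.

It remains to absorb $\mathcal B$. On $E$ we use $\theta_1\ls(\sup\psi)^2(1+\theta)$, which follows from Corollary~\ref{cormono} and~\eqref{Theta}. Outside $E$ we use $W\le1$ and~\eqref{hardy}. This leaves the integral of $W\eta^2\theta/(1+\theta)$, which we bound by applying~\eqref{stab} to $\max(\min(\psi,1),\sqrt{\theta/(1+\theta)})$. With~\eqref{fubini} and~\eqref{goal}, we find $\mathcal B\ls r^{-1/4}(1+\sup\psi)^2(\|\psi\|^2+\mathcal T)$. The lemma follows.
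\end{proof}

Using this lemma twice, we build a function of small norm which equals $S_0:=3^{10}$ wherever $Z$ is not layered.

\begin{lem}\label{lemshield}
Let $\Lambda\ge1$ be fixed and let $s\to\infty$. For every competitor $\varphi$ there is a locally Lipschitz function $S:\R^8\to[0,S_0]$ such that, with $C$ independent of $\Lambda$:
\begin{enumerate}
\item $\|S\|\le C\Lambda^{-1}\|\varphi\|$;
\item $S(x)\le CS(y)$ if $|x-y|\le100s$;
\item $Z$ is layered in $B_{500s}(z)$ whenever $z\in Z$ and $S(z)<S_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a small $d_0$ with $\bar k(d_0)\ge0.95$. Suppose that a limit in Proposition~\ref{propflat}, at a scale $r\le s$, contains a multiple hyperplane, or two hyperplanes at distance at most $d_0$. Then the zeros converging to them eventually belong to $E$, since the area in their $r$-balls is too large for a $\frac14$-Lipschitz graph.

\step{Step 1: detection of multiple sheets.} There is a fixed small $\tau>0$ such that, for $z\in Z$ and large $r\le s$,
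\be\label{gap}
\theta_r[\varphi](z)<1.8\ \Longrightarrow\ \theta_{\tau r}[\varphi](z)<1.2\ \text{ and }\ V(z)<\delta_1.
\ee
Indeed, by~\eqref{Theta}, Proposition~\ref{propflat} applies with centre $z$. One limit hyperplane passes through the centre. It is simple and no other one lies within distance $d_0$, for otherwise $\liminf\theta_r[\varphi](z)\ge1.9$. So $V(z)\to0$, and $B_{d_0r/2}(z)$ contributes at most $1+o(1)$ to $\theta_{\tau r}[\varphi](z)$. The exterior of this ball contributes at most $C\tau^{23}\theta_r[\varphi](z)$.

Let $n$ be a large integer, and let $\chi_0:\R\to[0,1]$ be smooth, equal to $0$ below $1.2$ and to $1$ above $1.8$. Set
$$\chi=n^{-2}\sum_{j=1}^{n^2}\chi_0\big(\theta_{\tau^js}[\varphi]\big).$$
By~\eqref{gap}, $\chi=1$ on $Z\cap\{V\ge\delta_1\}$, and at each point of $\Gamma$ at most one term has a nonzero gradient. Lemma~\ref{lemlog} therefore gives $\int|\nabla\chi|^2\eta^2d\mu\ls n^{-2}\|\varphi\|^2$.

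If $z$ is isolated, $B_s(z)$ contributes at most $1.04$ to $\theta_{\tau^js}[\varphi](z)$, and the isolated points outside this ball contribute $O(\tau^{23})$. So $\chi(z)>0$ implies that $\theta_{\tau^js}[1_E](z)\ge0.1$ for some $j$. By Fubini's theorem, $\int\chi^2\eta^2d\mu\ls n^2\int_E\eta^2d\mu$. In view of~\eqref{massE} and of the choice of $R$, we get $\|\chi\|\ls\|\varphi\|/n$ for large $s$.

\step{Step 2: definition of $S$.} Let $\psi=\varphi+n\chi$, so that $\|\psi\|\ls\|\varphi\|$, and let
$$S=\min\big(S_0,\ \Lambda^{-1}\operatorname{arsinh}\sqrt{\theta_s[\psi]}\big).$$
Property (2) is clear. The gradient part of (1) is Lemma~\ref{lemlog}. For the other part, we use~\eqref{massE} on $E$, while $\int_{Z\setminus E}S^2\eta^2d\mu\ls\Lambda^{-2}\int\psi^2\eta^2d\mu$ by Fubini's theorem.

If $S(z)<S_0$, then $\theta_s[\psi](z)\le\sinh^2(\Lambda S_0)$, and Proposition~\ref{propflat} applies at scale $s$. Suppose that a multiple limit hyperplane meets $B_{1000}$. Then $\chi=1$ at the zeros converging to it, so $\theta_s[\psi](z)\ge cn^2$. This is impossible if $n$ has been fixed large in terms of $\Lambda$. Property (3) follows from the last part of Proposition~\ref{propflat}.
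\end{proof}

The layered region is handled by means of the distance between sheets. Let $F(\ell)=(3-\ell/s)^{10}$ until $-F'/F$ reaches $7/4$, and continue $F$ in a $C^1$ way by a multiple of $e^{-7\ell/4}$. Then
\be\label{F}
3/s\le-F'/F\le7/4,\qquad FF''\ge0.9F'^2,\qquad F^2\ls e^{11s-7\ell/2}.
\ee
Let $\tilde S=S+F(40s)$. Define $\varphi_\pm=(F(\ell_\pm)-\tilde S)_+$ on $Z\cap\{S<S_0\}$, and $\varphi_\pm=0$ elsewhere. These functions are locally Lipschitz on $\Gamma$.

\begin{lem}\label{lemfine}
As $s\to\infty$, $\|\varphi_\pm\|\le C\|S\|+o(1)$, with $C$ independent of $\Lambda$.
\end{lem}

\begin{proof}
By symmetry we consider only $\varphi_+$. We write $\ell=\ell_+$, $w=w_+$, $F=F(\ell)$ and
$$\mathcal E=\|S\|^2+F(40s)^2R^8+R^{-2}\int\varphi_+^2\eta^2d\mu.$$
On $Z\cap\{V\ge\delta_1\}$ we have $S=S_0$ and $\varphi_+=0$. So~\eqref{stab} gives
\be\label{aux}
\int V^*\tilde S^2\eta^2d\lambda\ls\mathcal E,\qquad\int V^*\varphi_+^2\eta^2d\lambda\ls\|\varphi_+\|^2.
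\ee
If $\varphi_+(z)>0$, then $\ell(z)<40s$. Let $z^\sharp$ be the nearest point on the next graph. Lemma~\ref{lemtoda} applies at $z$ and at $z^\sharp$. The map $z\mapsto z^\sharp$ is injective, has Jacobian $1+o(1)$ and changes $\eta$ by a factor $1+o(1)$. Since $\ell(z^\sharp)\le\ell(z)$, we have $F(\ell(z))\le(\varphi_++\tilde S)(z^\sharp)$.

\step{Step 1: use of the equation.} Let $d_1$ be the distance to the next graph, so that $\Delta_\Gamma\ell=\Delta d_1-\nabla^2d_1(\nu,\nu)-H\,\nu\cdot\nabla d_1$. Here $\Delta d_1\le H(z^\sharp)$ and $\nu\cdot\nabla d_1=-1+o(1)$. Also $|\nabla^2d_1(\nu,\nu)|\le o(1/s)|\nabla\ell|^2$, because $\nabla^2d_1\nabla d_1=0$. Lemma~\ref{lemtoda} and~\eqref{F} give
$$\Delta_\Gamma F\ge0.89\frac{|\nabla F|^2}F-\Big(\frac7{4\sigma}\big(w(z)+w(z^\sharp)\big)+o(1)\big(V^*(z)+V^*(z^\sharp)\big)\Big)F.$$
We multiply by $\Psi\eta^2$, where $\Psi=(F-\tilde S^{1.89}F^{-0.89})_+$. On $\{F>\tilde S\}$ one has
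$$\partial_F\Psi+0.89\,\Psi/F=1.89,\qquad|\partial_{\tilde S}\Psi|\le2,\qquad\Psi\le\min(F,2\varphi_+).$$
We integrate by parts, and we change variables in the terms evaluated at $z^\sharp$. Young's inequality and~\eqref{aux} then yield
\be\label{step1}
1.88\int|\nabla\varphi_+|^2\eta^2d\mu\le1.76\cdot\frac2\sigma\int w\varphi_+^2\eta^2d\mu+C\mathcal E.
\ee

\step{Step 2: use of stability.} We apply~\eqref{sharp} to $f=\varphi_+\eta$, with a small $\kappa$. The last integral there vanishes, and $Q\ge w-o(V^*)$.

In the double integral, given $\hat x=z$, we keep only the pairs with $d(x),d(y)\le T$ and with $\hat y$ on the next graph, within distance $T\sqrt\ell$ of $z^\sharp$. They lie in $\cN^c$. As in Lemma~\ref{lemtoda}, the resulting measure in $\hat y$ is symmetric about $z^\sharp$ up to a factor $1+o(1)$. If $T$ is large, its mass is at least
$$(1-\kappa)\bar K(\ell)\iint M(t)M(\tau)e^{t+\tau}dt\,d\tau=(1-\kappa)w(z).$$
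The curvatures are $o(1/s)$, so $\ell(\hat y)$ is at most $\ell(z)+o(1)$ plus a linear function of $\hat y-z^\sharp$. By the convexity of $F$ and Lemma~\ref{lemshield}(2), the mean of $\varphi_+(\hat y)$ is at least $(1-o(1))\varphi_+(z)-C\tilde S(z)$. Using~\eqref{aux} again, we obtain
$$\frac2\sigma\int w\varphi_+^2\eta^2d\mu\le1.01\int|\nabla\varphi_+|^2\eta^2d\mu+C\mathcal E.$$
Together with~\eqref{step1}, this gives $\|\varphi_+\|^2\ls\mathcal E$.

\step{Step 3: the remainder.} By~\eqref{F}, $F(40s)^2R^8\to0$. Moreover $V\gs w\gs e^{-\ell}$ where $\varphi_+>0$, so $\varphi_+^2\ls e^{11s}V^{7/2}$. Distinguishing whether $\kappa V\ge R^{-2}$ or not, we get
$$R^{-2}\int\varphi_+^2\eta^2d\mu\le\kappa\int V\varphi_+^2\eta^2d\mu+C_\kappa e^{11s}R^{-9}R^8.$$
For small $\kappa$, the first term is absorbed thanks to~\eqref{aux}. The second one tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th3}$]
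By Lemma~\ref{lemdecay}, we may assume that $u(0)=0$. If $V(0)=0$, then $u$ is a kink by Lemma~\ref{lemcoer}. Suppose that $V(0)>0$, and let $m_s$ be the infimum of $\|\varphi\|$ over all competitors. For large $s$, the set $E$ contains $Z\cap B_2$. So $\liminf_{s\to\infty}m_s>0$ by~\eqref{massE}.

Take a competitor with $\|\varphi\|\le2m_s$, and construct $S$ and $\varphi_\pm$ from it. We claim that
$$\tilde\varphi=\min(1,S+\varphi_++\varphi_-)$$
is a competitor. Let $z\in E$. If $S(z)=S_0$, then $\tilde\varphi(z)=1$. Otherwise $Z$ is layered in $B_{500s}(z)$, and in particular $V^*(z)\le s^{-2}$. Since $z$ is not isolated, a second graph meets $B_s(z)$. Then $\min\ell_\pm(z)\le s$, and $S+\varphi_++\varphi_-\ge F(s)-F(40s)\ge1$ at $z$. This proves the claim.

Lemmas~\ref{lemshield} and~\ref{lemfine} now give
$$m_s\le\|\tilde\varphi\|\le C\Lambda^{-1}m_s+o(1).$$
With $\Lambda=2C$, we find that $m_s\to0$, a contradiction. This proves Theorem~\ref{th3}, and with it Theorems~\ref{th1} and~\ref{th2}.
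\end{proof}

\end{document}
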